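\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Ha}{\mathcal H}

\begin{document}
\title{Roots of Line Bundles on Covering Manifolds\\
and the Conjectures of Hopf and Singer}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that if the polarization of a compact K\"ahler manifold has a $k$-th
root on a Galois covering, and the symmetry group of the root is sofic, then
the $L^2$ Betti numbers outside the middle degree are $O(1/\log k)$. The proof
counts small eigenvalues by their $\Gamma$--dimension, as in the holomorphic
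Morse inequalities on coverings, with the exponent $1/k$ in place of $k$. We
deduce Singer's conjecture for the aspherical K\"ahler manifolds whose
fundamental group has sofic finite central extensions. We also prove Hopf's
sign conjecture, and its versions for holomorphic forms and perverse sheaves,
for every complex projective manifold which is a $K(\pi,1)$ in the \'etale
sense. Neither curvature nor linear representations are used.
\end{abstract}

\section{Introduction}

Let us begin with a compact K\"ahler manifold $(X,\omega)$ of dimension $n$ on
whose universal covering $\widetilde X$ one can write $\omega=d\beta$. Gromov
\cite{Gr} proved that if $\beta$ is bounded, then $\widetilde X$ has no
non--zero $L^2$ harmonic form of degree $j\ne n$. By Atiyah's index theorem
\cite{At} it follows that
\begin{equation}\label{signs}
(-1)^n\chi(X)\ge0,\qquad (-1)^{n-p}\chi(X,\Omega^p_X)\ge 0\quad(0\le p\le n).
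\end{equation}
Singer's conjecture predicts the same vanishing for every aspherical $X$, and
the conjecture of Hopf, in Thurston's form, predicts the first inequality (see
\cite[Chapter 11]{Lu2}). The other inequalities were conjectured by Arapura,
Maxim and Wang \cite{AMW}. If $X$ is aspherical a primitive $\beta$ exists, but
there is no control of its growth. We shall prove the vanishing without any
condition on $\beta$, under an approximation hypothesis on $\pi_1(X)$.

Primitives of linear growth, and hence manifolds of non--positive curvature,
were treated by Cao and Xavier \cite{CX} and by Jost and Zuo \cite{JZ}. Di Cerbo
and Lombardi \cite{DL} obtained vanishing results from conditions on the
Albanese map. For aspherical projective $X$, Liu, Maxim and Wang \cite{LMW}
conjectured that $\chi(X,P)\ge0$ for every perverse sheaf $P$. After work of
Arapura and Wang \cite{AW}, this was proved by Deng and Wang \cite{DW} when
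$\pi_1(X)$ has an almost faithful linear representation.

All manifolds and coverings below are connected, and coverings are unramified.
Let $M\to X$ be a Galois covering with group $\Gamma$, and let $U$ be a
fundamental domain. If $G$ is a closed $\Gamma$--invariant space of $L^2$ forms
with orthonormal basis $(\varphi_l)$, its $\Gamma$--dimension is
$$\dim_\Gamma G=\sum_l\int_U|\varphi_l|^2\,dV.$$
For finite $\Gamma$ this is $\dim G/|\Gamma|$. We write $\Ha^j_{(2)}(M)$ and
$\Ha^{p,q}_{(2)}(M)$ for the spaces of $L^2$ harmonic forms.

A countable group $G$ is \emph{sofic} if there are non--empty finite sets
$W_\nu$ and maps $\phi_\nu:G\to\operatorname{Sym}(W_\nu)$ such that, for fixed
$g,h\in G$,
$$\phi_\nu(g)\phi_\nu(h)w=\phi_\nu(gh)w,\qquad
\phi_\nu(g)w\ne w\ \text{ if } g\neq1,$$
for almost all $w\in W_\nu$. Here ``almost all'' means a proportion which tends
to $1$ as $\nu\to\infty$. Residually finite groups are sofic, and so is a group
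with a sofic subgroup of finite index \cite{ES2}.

Let $a\in H^2(X,\Z)$ and $k\ge2$. We say that $a$ has a \emph{sofic $k$-th root
on $M$} in either of the following cases:
\begin{itemize}
\item[(A)] $\Gamma$ is finite and the pull--back of $a$ is divisible by $k$ in
$H^2(M,\Z)$;
\item[(B)] there is a central extension
$1\to\Z/k\to\Gamma_k\to\Gamma\to1$, with $\Gamma_k$ sofic, whose class pulls
back to $a$ mod $k$ under the classifying map $X\to B\Gamma$.
\end{itemize}
If $a=c_1(E)$, the group $\Gamma_k$ in (B) consists of the lifts of the deck
transformations to a $k$-th root of the pull--back of $E$. Our main result is
the following.

\begin{theorem}\label{main}
Let $X$ be a compact K\"ahler manifold of dimension $n$, and let
$a_1,\dots,a_r\in H^2(X,\Z)$ be classes whose real span contains a K\"ahler
class. There is a constant $C$, depending only on $X$ and the $a_i$, such that
the following hold for every $k\ge2$ and every Galois covering $M$ on which each
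$a_i$ has a sofic $k$-th root.

\noindent
i) Outside the middle degree:
$$\dim_\Gamma\Ha^j_{(2)}(M)\le\frac{C}{\log k},\qquad j\ne n.$$
ii) In the middle degree, for $0\le p\le n$:
$$\left|\dim_\Gamma\Ha^{p,n-p}_{(2)}(M)-(-1)^{n-p}\chi(X,\Omega^p_X)\right|
\le\frac{C}{\log k}.$$
iii) For the Euler characteristic:
$$\left|\dim_\Gamma\Ha^{n}_{(2)}(M)-(-1)^n\chi(X)\right|\le\frac{C}{\log k}.$$
\end{theorem}

\noindent
Taking the universal covering and letting $k\to\infty$ we obtain

\begin{corollary}\label{singer}
Let $(X,\omega)$ be a compact K\"ahler manifold such that $\omega$ is exact on
$\widetilde X$, for instance an aspherical one. Suppose that, for infinitely
many $k$, the central extensions of $\pi_1(X)$ by $\Z/k$ are sofic. Then
$\Ha^j_{(2)}(\widetilde X)=0$ for $j\ne n$, and \eqref{signs} holds. In
particular, Singer's conjecture is true for the aspherical compact K\"ahler
manifolds whose fundamental group is residually finite and good.
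\end{corollary}

\noindent
A group is \emph{good}, in the sense of Serre \cite{Se}, if it has the same
cohomology with finite coefficients as its profinite completion. Similarly, $X$
is an \emph{\'etale $K(\pi,1)$} if the natural map
$H^*(\widehat{\pi_1(X)},F)\to H^*(X,F)$ is an isomorphism for every finite local
system $F$. This is the notion of asphericity used in algebraic geometry. It
includes all aspherical manifolds with good fundamental group, residually finite
or not. For this class no further hypothesis is needed.

\begin{corollary}\label{etale}
Let $X$ be a compact K\"ahler manifold which is an \'etale $K(\pi,1)$. Then
\eqref{signs} holds, and for $j\neq n$ the ratio $b_j(Y)/\deg(Y/X)$ tends to $0$
along the directed set of finite Galois coverings $Y\to X$. If $X$ is projective,
then $\chi(X,P)\ge0$ for every perverse sheaf $P$ of complex vector spaces on $X$.
\end{corollary}

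\noindent
Thus the \'etale forms of the conjectures of Hopf and of Liu, Maxim and Wang hold
for all complex projective manifolds. We do not prove Singer's conjecture for
all aspherical K\"ahler manifolds. We have not been able to remove the
hypothesis on the central extensions from Corollary \ref{singer}, and we do not
know whether it follows from residual finiteness alone.

The plan of the proof resembles that of the holomorphic Morse inequalities on coverings
of Todor and Chiose \cite{TC}, which rest on Shubin's treatment \cite{Sh} of the
Witten deformation. There the $L^2$ cohomology is bounded by the
$\Gamma$--counting function of a Laplacian twisted by $E^k$. This function is
then compared, uniformly in $k$, with the ordinary counting function of a problem
with discrete spectrum. We take the same two steps for a twist by the curvature
of $E^{1/k}$. The problem with discrete spectrum now lives on a finite complex,
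and Demailly's spectral asymptotics are replaced by L\"uck's bound for the small
eigenvalues of an integral matrix \cite{Lu1}, which Elek and Szab\'o \cite{ES1}
applied to sofic groups. Two more ideas are taken from \cite{Gr}: to play the
injectivity of the Lefschetz map against its vanishing, and to use fractional
powers of a line bundle on a covering. The first of them was also used for
perverse sheaves on abelian varieties by Bhatt, Schnell and Scholze \cite{BSS}.
The new point is Lemma \ref{integral}: once a $k$-th root exists, the twisted
operator is equivalent to an integral matrix, with bounds independent of $k$.

\section{Counting Functions and Estimates}

In this section $X$ is any finite connected simplicial complex with ordered
vertices, $m$ is the number of its simplices, and $a$ is an integral
$2$--cocycle on $X$. We put
$$c=m\,(\max|a|+4).$$
A \emph{complex over $X$} is a simplicial complex $Y$ with a simplicial map
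$Y\to X$ which is injective on the closed star of each vertex. Coverings are
examples. The vertices of each simplex of $Y$ inherit an order, and the
pull--back of $a$ to $Y$ is again denoted by $a$.

Let $C^j(Y)$ be the Hilbert space of square summable complex $j$--cochains, with
the simplices as orthonormal basis. For a bounded cochain $b$ we use the
Alexander--Whitney product $b\cup u$, which satisfies
\begin{equation}\label{leibniz}
d(b\cup u)=db\cup u+(-1)^{\deg b}\,b\cup du .
\end{equation}
The matrices of $d$ and of $b\cup\cdot$ have at most $m$ non--zero entries in each
row and column. Hence
\begin{equation}\label{norms}
\|d\|\le m,\qquad\|b\cup\cdot\|\le m\sup|b| .
\end{equation}
Fix a degree $j$. The operators whose eigenvalues we shall count are
\begin{gather*}
D_k:C^j(Y)\oplus C^{j+1}(Y)\longrightarrow C^{j+1}(Y)\oplus C^{j+2}(Y),\\
D_k(u,v)=\Bigl(du,\ \frac1k\,a\cup u-dv\Bigr),\qquad H_k^Y=D_k^*D_k .
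\end{gather*}
By \eqref{norms} we have $0\le H_k^Y\le c^2$. For finite $Y$, let
$N(\lambda,H^Y_k)$ be the number of eigenvalues not exceeding $\lambda$, counted
with multiplicity.

Now let $M\to X$ be a Galois covering with group $\Gamma$. The $\Gamma$--trace of
an equivariant operator on cochains is the sum of its diagonal entries over one
lift of each simplex. The $\Gamma$--dimension of a closed invariant subspace, or
$\Gamma$--module, is the $\Gamma$--trace of the orthogonal projection onto it.
For bounded equivariant operators $A$ and $H\ge0$, we denote by $\rank_\Gamma A$
the $\Gamma$--dimension of the closure of the range of $A$, and by
$N_\Gamma(\lambda,H)$ that of the spectral subspace of $H$ for $[0,\lambda]$. We
need two standard facts, proved in \cite{Sh} and \cite[Chapters 1 and 2]{Lu2}.

\begin{proposition}\label{standard}
i) If $A$ is a bounded equivariant operator defined on a $\Gamma$--module $L$,
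then $\dim_\Gamma L=\dim_\Gamma\ker A+\rank_\Gamma A$.

\noindent
ii) If $(Hf,f)\le\lambda\|f\|^2$ for all $f$ in a $\Gamma$--module $L$, then
$\dim_\Gamma L\le N_\Gamma(\lambda,H)$.
\end{proposition}

Let $Z^j\subset C^j(M)$ be the space of cocycles and
$\bar H^j(M)=Z^j/\overline{dC^{j-1}(M)}$ the reduced cohomology. We wish to
estimate
$$\rho_j(a)=\rank_\Gamma\bigl(a\cup\cdot:\bar H^j(M)\to\bar H^{j+2}(M)\bigr).$$
The first step is an inequality of Morse type: the classes which are not
annihilated by $a$ produce small positive eigenvalues.

\begin{lemma}\label{morse}
$\rho_j(a)\le N_\Gamma(c^2/k^2,H^M_k)-N_\Gamma(0,H^M_k)$.
\end{lemma}

\begin{proof}
For $(u,v)\in Z^j\oplus Z^{j+1}$ we have
$\|D_k(u,v)\|=\frac1k\|a\cup u\|\le\frac ck\|u\|$. Proposition
\ref{standard} ii) gives
$$N_\Gamma(c^2/k^2,H^M_k)\ge\dim_\Gamma Z^j+\dim_\Gamma Z^{j+1}.$$
Consider next the map $(u,v)\mapsto u$ on $\ker D_k$. Its kernel is
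$0\oplus Z^{j+1}$. Its range lies in the kernel of the map
$Z^j\to\bar H^{j+2}(M)$, $u\mapsto[a\cup u]$, and this kernel has
$\Gamma$--dimension $\dim_\Gamma Z^j-\rho_j(a)$. By Proposition
\ref{standard} i),
$$N_\Gamma(0,H^M_k)=\dim_\Gamma\ker D_k\le
\dim_\Gamma Z^{j+1}+\dim_\Gamma Z^j-\rho_j(a).$$
The lemma follows by subtraction.
\end{proof}

The second step shows that on a finite complex carrying a $k$-th root there are
few such eigenvalues.

\begin{lemma}\label{integral}
Let $Y$ be a finite complex over $X$, with at most $w$ vertices over each vertex
of $X$. Suppose that $a$ is a coboundary modulo $k$ on $Y$. Then
\begin{equation}\label{count}
N(\lambda,H_k^Y)-N(0,H_k^Y)\le\frac{2mw\log c}{\log(1/(c^4\lambda))},
\qquad 0<\lambda<c^{-4}.
\end{equation}
\end{lemma}

\begin{proof}
Write $a=d\theta+k\eta$, where $\theta$ is a $1$--cochain with values in
$\{0,\dots,k-1\}$ and $\eta$ is an integral $2$--cochain. Since $|d\theta|<2k$,
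we have $|\eta|\le\max|a|+2$. Put $Tu=\frac1k\,\theta\cup u$. Then $\|T\|\le m$,
and \eqref{leibniz} gives
$$\frac1k\,a\cup u=\eta\cup u+d(Tu)+T(du).$$
Therefore $D_k=S_2BS_1$, where
\begin{gather*}
S_1(u,v)=(u,v-Tu),\qquad S_2(u',v')=(u',v'+Tu'),\\
B(u,v)=(du,\ \eta\cup u-dv).
\end{gather*}
By \eqref{norms} the operators $S_1^{\pm1}$, $S_2^{\pm1}$ and $B$ have norm at
most $c$. Thus $B$ and $D_k$ have the same rank, and the $i$-th singular value of
$B$ is at most $c^2$ times that of $D_k$. If $l$ denotes the left side of
\eqref{count}, it follows that $B^*B$ has at least $l$ eigenvalues in
$(0,c^4\lambda]$.

We conclude by the argument of L\"uck \cite{Lu1}. The matrix $B^*B$ is integral.
The product of its non--zero eigenvalues is, up to sign, a non--zero coefficient
of its characteristic polynomial, so it is at least $1$. A simplex of $Y$ is
determined by its image in $X$ and its first vertex, so the size of the matrix is
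at most $mw$. Every eigenvalue is at most $c^2$. Hence
$1\le(c^4\lambda)^l\,c^{2mw}$, which is \eqref{count}.
\end{proof}

To pass from finite complexes to $M$ we use the sofic group $\Gamma_k$.

\begin{lemma}\label{models}
Suppose that $a$ has a sofic $k$-th root on $M$. There are finite complexes
$Y_\nu$ over $X$, with $w_\nu$ vertices over each vertex of $X$, such that $a$ is
a coboundary modulo $k$ on each $Y_\nu$ and
\begin{equation}\label{moments}
\lim_{\nu\to\infty}\frac1{w_\nu}\operatorname{Tr}\bigl(H_k^{Y_\nu}\bigr)^l
=\operatorname{Tr}_\Gamma\bigl(H_k^M\bigr)^l,\qquad l=0,1,2,\dots
\end{equation}
\end{lemma}

\begin{proof}
In case (A) take $Y_\nu=M$ and $w_\nu=|\Gamma|$. Consider case (B).

The covering is described by elements $g_{yx}\in\Gamma$, one for each edge $x<y$
of $X$, with $g_{zy}g_{yx}=g_{zx}$ for each triangle $x<y<z$. The vertices of $M$
are the pairs $(x,\gamma)$. The simplices over $x_0<\dots<x_p$ are the sets
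$\{(x_i,\gamma_i)\}$ with $\gamma_i=g_{x_ix_h}\gamma_h$ for $h<i$. Choose lifts
$\hat g_{yx}\in\Gamma_k$. Their failure to satisfy the triangle relations is a
cocycle with values in the central subgroup $\Z/k$, and it represents the
pull--back of the class of the extension. So for a suitable generator $\zeta$ of
$\Z/k$, and after multiplying the lifts by powers of $\zeta$, we have
\begin{equation}\label{triangle}
\hat g_{zy}\,\hat g_{yx}=\zeta^{\,a(x,y,z)}\,\hat g_{zx}.
\end{equation}

Let $\phi_\nu:\Gamma_k\to\operatorname{Sym}(W_\nu)$ be as in the definition of
soficity. The integer $k$ is fixed, and we omit the index $\nu$. Almost all
points of $W$ lie in cycles of $\phi(\zeta)$ of length exactly $k$. Let $V$ be
the set of these cycles and $w=|V|$. Identify their union with $V\times\Z/k$ in
such a way that $\phi(\zeta)(v,i)=(v,i+1)$. The permutation $\phi(\hat g_{yx})$
commutes with $\phi(\zeta)$ at almost all points. Hence for almost all $v\in V$
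it has the form
$$\phi(\hat g_{yx})(v,i)=\bigl(s_{yx}v,\ i+\theta_{yx}(v)\bigr),\qquad i\in\Z/k.$$
The map $s_{yx}$ is injective where it is defined. Extend it to a permutation of
$V$, and extend $\theta_{yx}$ arbitrarily to a map $V\to\Z/k$. By
\eqref{triangle}, for each triangle of $X$ and almost all $v$,
\begin{gather}
s_{zy}s_{yx}v=s_{zx}v,\notag\\
\theta_{yx}(v)+\theta_{zy}(s_{yx}v)-\theta_{zx}(v)\equiv a(x,y,z)\pmod k .
\label{primitive}
\end{gather}

Define $Y$ as follows. Its vertices are the pairs $(x,v)$. Its simplices over
$x_0<\dots<x_p$ are the sets $\{(x_i,v_i)\}$ such that $v_i=s_{x_ix_h}v_h$ for
$h<i$ and \eqref{primitive} holds on each $2$--dimensional face. This is a
complex over $X$. The $\theta_{yx}(v)$ form a $1$--cochain on $Y$ whose
coboundary is $a$ modulo $k$.

Consider a word in the $g_{yx}^{\pm1}$, and let $h\in\Gamma_k$ be the value of
the same word in the $\hat g_{yx}^{\pm1}$. If the word is trivial in $\Gamma$,
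then $h$ is a power of $\zeta$, and the corresponding word in the $s_{yx}^{\pm1}$
fixes almost all $v$. Otherwise $\zeta^{-i}h\ne1$ for every $i$, and it moves
almost all $v$. Apply this to the finitely many words of bounded length, and
recall that \eqref{primitive} holds for almost all $v$. We find that, for each
$R$ and almost all $v$, the ball of radius $R$ about $(x,v)$ in $Y$ is
isomorphic over $X$ to the ball of radius $R$ about $(x,1)$ in $M$.

The diagonal entry of $(H_k^Y)^l$ at a simplex is bounded by $c^{2l}$. It depends
only on a ball about that simplex, regarded as a complex over $X$, whose radius
depends only on $l$. Summing these entries we obtain \eqref{moments}.
\end{proof}

\begin{theorem}\label{rank}
There is a constant $C_0$, depending only on $X$ and $a$, such that
$$\rho_j(a)\le\frac{C_0}{\log k}$$
for every $j$, every $k\ge2$ and every Galois covering $M$ on which $a$ has a
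sofic $k$-th root.
\end{theorem}

\begin{proof}
Let $\mu_\nu$ and $\mu$ be the measures with distribution functions
$N(\lambda,H_k^{Y_\nu})/w_\nu$ and $N_\Gamma(\lambda,H_k^M)$. They are supported
in $[0,c^2]$, so \eqref{moments} shows that $\mu_\nu\to\mu$ weakly. The interval
$(0,\lambda)$ is open, and Lemma \ref{integral} gives
$$\mu\bigl((0,\lambda)\bigr)\le\liminf_{\nu\to\infty}
\mu_\nu\bigl((0,\lambda)\bigr)\le\frac{2m\log c}{\log(1/(c^4\lambda))},
\qquad0<\lambda<c^{-4}.$$
Suppose that $k\ge2c^6$ and take $\lambda=2c^2/k^2$. Then
$1/(c^4\lambda)\ge k$, and by Lemma \ref{morse}
$$\rho_j(a)\le\mu\bigl((0,c^2/k^2]\bigr)\le\frac{2m\log c}{\log k}.$$
For $k<2c^6$ we use the trivial bound $\rho_j(a)\le m$. In both cases we may take
$C_0=m\log(2c^6)$.
\end{proof}

\section{Vanishing Theorems and Euler Characteristics}

We return to a compact K\"ahler manifold $X$. Fix a smooth triangulation and
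represent $a_1,\dots,a_r$ by integral cocycles. Choose a K\"ahler form $\omega$
with $[\omega]=\sum t_ia_i$, $t_i\in\R$, and lift it to $M$. The
$\Gamma$--dimensions of the harmonic spaces do not depend on the metric chosen on
$X$, because these spaces are isomorphic to reduced $L^2$ cohomology groups.

By Dodziuk's theorem \cite{Do}, integration over simplices induces an isomorphism
of $\Gamma$--modules
$$I:\Ha^j_{(2)}(M)\longrightarrow\bar H^j(M).$$
All derivatives of an $L^2$ harmonic form are in $L^2$. Such a form is therefore
a smooth closed form on $X$ with values in the flat bundle with fibre
$\ell^2\Gamma$, and $I$ is induced by the de Rham map with these coefficients.
The de Rham map is linear over $H^*(X,\R)$. Moreover $\omega\wedge\cdot$ is
bounded and commutes with the Laplacian, so it preserves $L^2$ harmonic forms.
Consequently
\begin{equation}\label{product}
I(\omega\wedge u)=\sum_{i=1}^rt_i\,a_i\cup I(u),\qquad u\in\Ha^j_{(2)}(M).
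\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]
For $j<n$ the map $u\mapsto\omega\wedge u$ is pointwise injective on $j$--forms.
By \eqref{product} the map
$$\bar H^j(M)\longrightarrow\bar H^{j+2}(M)^{\oplus r},\qquad
u\longmapsto(a_1\cup u,\dots,a_r\cup u),$$
is injective. Proposition \ref{standard} i) and Theorem \ref{rank} give
$$\dim_\Gamma\Ha^j_{(2)}(M)\le\sum_{i=1}^r\rho_j(a_i)\le\frac{C}{\log k}.$$
The Hodge star operator gives the same bound in degree $2n-j$. This proves i).

Since $M$ is complete and K\"ahler,
$\Ha^j_{(2)}(M)=\bigoplus_{p+q=j}\Ha^{p,q}_{(2)}(M)$. Atiyah's theorem \cite{At},
for the Dolbeault and de Rham complexes, reads
$$\sum_q(-1)^q\dim_\Gamma\Ha^{p,q}_{(2)}(M)=\chi(X,\Omega^p_X),\qquad
\sum_j(-1)^j\dim_\Gamma\Ha^j_{(2)}(M)=\chi(X).$$
All terms of total degree different from $n$ are bounded by i). After increasing
$C$ we get ii) and iii).
\end{proof}

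\begin{proof}[Proof of Corollary \ref{singer}]
Let $\Gamma=\pi_1(X)$. The real classes which vanish on the image of
$H_2(\widetilde X,\Z)$ form a rational subspace of $H^2(X,\R)$, and it contains
$[\omega]$. Choose integral classes $a_1,\dots,a_r$ which span it. They pull back
to zero in $H^2(\widetilde X,\Z)=\operatorname{Hom}(H_2(\widetilde X,\Z),\Z)$. By
the exact sequence
$$0\longrightarrow H^2(\Gamma,\Z)\longrightarrow H^2(X,\Z)\longrightarrow
H^2(\widetilde X,\Z)$$
they come from $H^2(\Gamma,\Z)$. Their reductions modulo $k$ thus define central
extensions of $\Gamma$ by $\Z/k$, and (B) holds for infinitely many $k$. Let
$k\to\infty$ in Theorem \ref{main}. A module of $\Gamma$--dimension zero is
trivial, so i) gives the vanishing, while ii) and iii) give \eqref{signs}.

Suppose now that $\Gamma$ is good. Every class in $H^2(\Gamma,\Z/k)$ then comes
from a finite quotient, so it vanishes on a subgroup $\Gamma'$ of finite index.
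The corresponding extension contains a copy of $\Gamma'$ with finite index. If
$\Gamma$ is residually finite, or merely sofic, the extension is therefore sofic.
\end{proof}

On finite coverings the same count applies to perverse sheaves. We normalize them
so that $\C_X[n]$ is perverse. The pointwise injectivity of $\omega\wedge\cdot$
is replaced by the following case of Kashiwara's conjecture.

\begin{theorem}[Sabbah \cite{Sa}, Mochizuki \cite{Mo}]\label{HL}
Let $Y$ be a complex projective manifold, $E$ an ample line bundle and $P$ a
semisimple perverse sheaf of complex vector spaces on $Y$. Then
$c_1(E)^j:H^{-j}(Y,P)\to H^j(Y,P)$ is an isomorphism for every $j\ge0$.
\end{theorem}

\begin{proposition}\label{perverse}
Let $X$ be a projective manifold, $E$ an ample line bundle and $P$ a perverse
sheaf of complex vector spaces on $X$. There is a constant $C$ such that
$$\sum_{j\ne0}\dim H^j(Y,\pi^*P)\le\frac{C\deg\pi}{\log k}$$
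for every $k\ge2$ and every finite Galois covering $\pi:Y\to X$ such that
$\pi^*c_1(E)$ is divisible by $k$ in $H^2(Y,\Z)$.
\end{proposition}

\begin{proof}
Choose a triangulation compatible with a stratification adapted to $P$, and
represent $c_1(E)$ by an integral cocycle $a$. By \cite[Theorem 8.1.11]{KS}, $P$
is represented by a bounded complex of sheaves which are constant and of finite
rank on the open simplices. This amounts to bounded complexes $P(\sigma)$ of
finite dimensional vector spaces, with compatible maps $P(\sigma)\to P(\tau)$ for
$\sigma\subset\tau$. The groups $H^*(Y,\pi^*P)$ are computed by the total complex
$$C^*(Y,P)=\bigoplus_{\sigma\subset Y}P(\pi\sigma)[-\dim\sigma].$$
Simplicial cochains act on it by the Alexander--Whitney formula, in which the
value on the back face of a simplex is carried to that simplex by the given maps.
This action satisfies \eqref{leibniz} and induces the cup product.

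We first prove the estimate for a simple perverse sheaf $P$ of
$\Q$--vector spaces, for which the description above holds over $\Q$. Choose
bases of all terms of all $P(\sigma)$. Their images under the finitely many
composites of the structure maps and differentials generate lattices which are
stable under these maps.Take bases of these lattices and declare them orthonormal. The differential of
$C^*(Y,P)$, and the product with an integral cochain, are then integral matrices.
The bounds \eqref{norms} hold, and the total dimension is at most $m\deg\pi$, if
$m$ is replaced by a larger constant depending only on $P$ and the triangulation.
Together with \eqref{leibniz}, these are the only properties of cochains used in
Lemmas \ref{morse} and \ref{integral}. Those lemmas, with $\lambda=c^2/k^2$, give
for large $k$
\begin{equation}\label{rankP}
\rank\bigl(a\cup\cdot:H^j(Y,\pi^*P)\to H^{j+2}(Y,\pi^*P)\bigr)
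\le\frac{C\deg\pi}{\log k}.
\end{equation}
For the remaining $k$ this is trivial after increasing $C$.

The sheaf $P$ is the intermediate extension of an irreducible local system. This
local system remains semisimple after extension of scalars to $\C$ and after
restriction to a subgroup of finite index. Hence $\pi^*P\otimes\C$ is semisimple.
By Theorem \ref{HL} the map in \eqref{rankP} is injective for $j<0$, and $H^j$
and $H^{-j}$ have the same dimension. This proves the estimate for simple sheaves
over $\Q$. By the long exact sequences of a composition series, it holds for
every perverse sheaf over $\Q$.

Finally let $P$ be defined over $\C$. The property of being constructible and
perverse for the given stratification depends only on the dimensions of the
cohomology of finitely many complexes. These are the stalks $P(\sigma)$, the
costalks $\bigoplus_{\tau\supset\sigma}P(\tau)[-\dim\tau]$, and the cones of the
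maps $P(\sigma)\to P(\tau)$ for simplices whose interiors lie in the same stratum.
Choose bases. Let $R\subset\C$ be the $\Q$--algebra generated by the entries of
all the structure maps and differentials, and by the inverses of the non--zero
minors of the differentials of these complexes. It is finitely generated, so it
has a homomorphism onto a number field $K$. The specialized diagram defines a
perverse sheaf $P'$ over $K$, since the ranks in question are unchanged. Ranks
cannot increase under specialization, so for every $Y$ and $j$
$$\dim_\C H^j(Y,\pi^*P)\le\dim_KH^j(Y,\pi^*P')\le\dim_\Q H^j(Y,\pi^*P').$$
It remains to apply the previous case to $P'$, regarded as a sheaf over $\Q$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{etale}]
Let $a_1,\dots,a_r$ generate $H^2(X,\Z)$, and let $k\ge2$. Each $a_i$ mod $k$
comes from $H^2(\widehat{\pi_1(X)},\Z/k)$, and hence from a finite quotient of
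$\pi_1(X)$. So there is a finite Galois covering $Y_k$ on which all the $a_i$ are
divisible by $k$. Condition (A) holds on every finite Galois covering $Y$ which
dominates $Y_k$. Theorem \ref{main} gives, for such $Y$,
$$\frac{b_j(Y)}{\deg(Y/X)}\le\frac C{\log k}\qquad(j\ne n),$$
and also
$$(-1)^{n-p}\chi(X,\Omega^p_X)\ge-\frac C{\log k},\qquad
(-1)^n\chi(X)\ge-\frac C{\log k}.$$
If $X$ is projective and $P$ is perverse, Proposition \ref{perverse} applied to
$\pi:Y_k\to X$ gives
$$\chi(X,P)=\frac{\chi(Y_k,\pi^*P)}{\deg\pi}\ge-\frac C{\log k}.$$
The constants do not depend on $k$, and the corollary follows as $k\to\infty$.
\end{proof}

\end{document}
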